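# The Weinstein conjecture for contact manifolds with symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,\xi)$ be a closed contact manifold of any dimension. We prove that if some nontrivial contactomorphism of finite order is contact isotopic to the identity, then every contact form for $\xi$ has a closed Reeb orbit. If a circle acts nontrivially on $(M,\xi)$, then the strong Weinstein conjecture holds. The contact form need not be invariant or nondegenerate, the momentum map may change sign, and no filling is assumed.

## 1. Introduction

Throughout, $(M,\xi)$ is a closed, connected, cooriented contact manifold, and $\mathrm{Cont}_0(M,\xi)$ is the group of contactomorphisms that are contact isotopic to the identity. Closed Reeb orbits have positive period and may be multiply covered.

The *Weinstein conjecture* asserts that every contact form for $\xi$ has a closed Reeb orbit. The *strong Weinstein conjecture* [ACH] asks for a nonempty finite collection of closed Reeb orbits whose classes sum to zero in $H_1(M;\mathbb Z)$.

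### Previously known results

Taubes [T] proved the Weinstein conjecture in dimension three. In higher dimensions it is known for special classes. These include:

- hypersurfaces in $\mathbb R^{2n}$ [V] and in manifolds with suitable holomorphic curves [HV, LT];
- overtwisted manifolds and their generalisations [AH, NR];
- certain open books and connected sums [DGZ, GZ].

A proof in general was announced in the preprint [Oh], which we do not use. The later account [E] describes the higher-dimensional conjecture as largely open.

Suppose a circle acts on $(M,\xi)$ with generator $Y$. For an *invariant* form $\alpha$, a closed Reeb orbit is found at a nonzero extremum of the momentum map $\alpha(Y)$. The problem is to treat all the other forms.

The best general result we know is due to Albers, Fuchs and Merry [AFM], and was refined by Meiwes and Naef [MN]. It says that the Weinstein conjecture holds if there is a *positive* loop of contactomorphisms. For a circle action, positivity means that $Y$ is a Reeb field. Macarini [Ma] and Irie [I] obtain closed characteristics from Hamiltonian circle actions on an ambient symplectic manifold, under hypotheses on that manifold and on the orbits.

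### New results

We remove the positivity hypothesis, and we need only a finite symmetry. For a loop $\{\phi^t\}_{t\in\mathbb R/\mathbb Z}$ of contactomorphisms based at the identity, its *orbit class* $\gamma$ is the class of $t\mapsto\phi^t(x)$. This class is central in $\pi_1(M)$, so we identify it with a free homotopy class.

**Theorem A.** *If $\mathrm{Cont}_0(M,\xi)$ contains a nontrivial element of finite order, then the Weinstein conjecture holds for $(M,\xi)$.*

*More precisely, let $g$ have prime order $p$, and let $\phi^t$ be a contact isotopy with $\phi^0=\mathrm{id}$ and $\phi^{t+1/p}=\phi^t\circ g$. Let $\gamma$ be the orbit class of this loop. Then every contact form for $\xi$ has a closed Reeb orbit in one of the classes $1,\gamma,\gamma^{-1}$.*

The second statement implies the first. Indeed, pass to a power $g$ of prime order. Choose an isotopy from $\mathrm{id}$ to $g$ on $[0,1/p]$ that is stationary near the ends, and extend it by the given relation.

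**Theorem B.** *If the circle $\mathbb R/\mathbb Z$ acts nontrivially on $(M,\xi)$, then the strong Weinstein conjecture holds for $(M,\xi)$.*

*More precisely, let $Y$ be the generator and $\gamma$ the orbit class. Let $\alpha$ be any contact form for $\xi$ without contractible closed Reeb orbits. Then:*

1. *$\gamma$ has infinite order.*
2. *If $\alpha(Y)$ is positive somewhere, $\alpha$ has a closed Reeb orbit in the class $\gamma$. If $\alpha(Y)$ is negative somewhere, it has one in the class $\gamma^{-1}$.*

**Corollary C.** *Let a nontrivial compact connected Lie group $\mathsf G$ act effectively on $(M,\xi)$.*

1. *Every contact form has a contractible closed Reeb orbit in each of these cases: $\mathsf G$ is nonabelian; some circle subgroup has a fixed point; the centre of $\pi_1(M)$ is a torsion group.*
2. *If $\dim\mathsf G\ge2$, every contact form has a contractible closed Reeb orbit or infinitely many geometrically distinct closed Reeb orbits.*

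Theorem B covers every invariant contact structure on a principal circle bundle [DG], including $S\times S^1$ for every closed convex hypersurface $S$. Corollary C(2) covers every Bourgeois manifold $N\times T^2$ [B], for every contact manifold $N$ and every supporting open book. In the last two families the momentum map always changes sign. Bourgeois manifolds are also often not strongly fillable (see [AZ]).

We make no claim about contact manifolds without symmetry.

### Method and credits

The starting point is symplectization, as in the reduction scheme of de Lucas, Rivas, Vilariño and Zawora [LRVZ]. They lift a symmetry of a vector-valued contact form to the symplectization, where the momentum map is homogeneous. They then prescribe rays instead of values, with the components dilated *independently*.

We apply a similar dilation to $(\alpha,g^*\alpha,\dots,(g^{p-1})^*\alpha)$, whose components are permuted by $g$. Averaging the components would lose all information about the Reeb flow of $\alpha$. Dilating them independently moves their graphs into disjoint regions of the symplectization, where each keeps its own dynamics. If $\alpha$ has no closed orbits, this yields an equivariant family of arbitrarily high Hamiltonian "walls" with no nonconstant 1-periodic orbits (Section 4). A moduli problem with ray constraints (Section 3) then forces $g$ to fix every point. We use none of the theorems of [LRVZ].

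The moduli space of spheres is modelled on [HV]. The equivariant point constraint comes from Steenrod operations in Floer theory [Se, SZ], and the parametrisation of the walls imitates Milnor's join construction. Theorem A is a contact counterpart of the Hamiltonian no-torsion theorems [P, AS]. The proofs use no gluing and no virtual techniques.

## 2. Conventions and quoted facts

Fix a contact form $\alpha$ with Reeb field $R$, and put $m=\dim M$ and $S^1=\mathbb R/\mathbb Z$. Let $P=\mathbb R\times M$, with first coordinate $a$ and projection $\pi:P\to M$. Set
$$\lambda=e^a\alpha,\qquad \omega=d\lambda,\qquad \Sigma=\{a=0\}.$$
Fix a translation-invariant almost complex structure $J$ with $J\partial_a=R$ and $J\xi=\xi$, such that $J|_\xi$ is compatible with $d\alpha$. Norms refer to $\omega(\cdot,J\cdot)$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$, and $\chi'>0$ on $(0,1)$. Note that $\chi''=0$ wherever $\chi'=0$.

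Hamiltonian vector fields are defined by $\iota_{X_H}\omega=-dH$. A *1-orbit* is a 1-periodic orbit. We use three elementary facts.

**(H1)** If $H=k(a)$, then $X_H=e^{-a}k'(a)R$. A nonconstant 1-orbit of $H$ therefore projects to a closed Reeb orbit, run forwards if $k'>0$ and backwards if $k'<0$.

**(H2)** A coorientation-preserving contactomorphism lifts to a diffeomorphism of $P$ that preserves $\lambda$ and commutes with translations. We denote the lift by the same letter. A contact isotopy generated by $Y_t$ lifts to the flow of $H_t=e^a\alpha(Y_t)$, and $\lambda(X_{H_t})=H_t$.

**(H3)** If $H_t$ and $K$ have flows $\psi^t$ and $\kappa^t$, then $H_t+K\circ(\psi^t)^{-1}$ has flow $\psi^t\circ\kappa^t$.

The action of a loop $z$ is
$$\mathcal A_H(z)=\int_0^1H_t(z(t))\,dt-\int z^*\lambda .$$
For a Hamiltonian $F_{s,t}$, a solution $u:\mathbb R\times S^1\to P$ of Floer's equation
$$\partial_su+J(\partial_tu-X_{F_{s,t}}(u))=0\tag{1}$$
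satisfies
$$\frac d{ds}\mathcal A_{F_s}(u(s,\cdot))=-\int_0^1|\partial_su|^2dt+\int_0^1(\partial_sF_{s,t})(u)\,dt.\tag{2}$$
Its energy is $\iint|\partial_su|^2$. Besides standard Fredholm theory [MS], we quote two compactness results.

**(C1)** (Floer compactness without bubbling [Sa, MS]; recall that $\omega$ is exact.) Consider solutions of (1) with bounded energy and images in a fixed compact set, whose Hamiltonians converge in $C^\infty_{\rm loc}$. They have a $C^\infty_{\rm loc}$-convergent subsequence. The same holds for $J$-holomorphic maps on an open disc.

Apply this to translates of one finite-energy solution with bounded image. At an end where $F$ is independent of $s$, the loops $u(s,\cdot)$ then converge along some sequence to a 1-orbit.

**(C2)** ([AFM, Theorem 5.3].) Let $v_\nu:Z_\nu\to P$ be $J$-holomorphic maps from compact Riemann surfaces with boundary, of bounded genus, nonconstant on each component. Suppose that the Hofer energies
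$$\sup\Big\{\int_{Z_\nu}v_\nu^*d(\varphi(a)\alpha)\ :\ \varphi\in C^\infty(\mathbb R,[0,1]),\ \varphi'\ge0\Big\}$$
are bounded. Suppose also that $a\circ v_\nu$ is uniformly bounded below on $\partial Z_\nu$, and that $\min a\circ v_\nu\to-\infty$. Then, along a subsequence, there are cylinders in $Z_\nu$ on which translates of $v_\nu$ converge in $C^\infty_{\rm loc}$ to the trivial cylinder over a closed Reeb orbit. Nondegeneracy of $\alpha$ is not required.

We also need a form of Yorke's period estimate [Y].

**Lemma 1.** *Let $X_\nu\to X$ in $C^1_{\rm loc}$ be autonomous vector fields, and suppose that $DX=0$ at every zero of $X$. Let $z_\nu$ be nonconstant 1-orbits of $X_\nu$ in a fixed compact set. Then a subsequence converges to a nonconstant 1-orbit of $X$.*

*Proof.* A subsequence converges to a 1-orbit of $X$. Suppose the limit is a constant $q$. In a chart at $q$ we have $\ddot z_\nu=DX_\nu(z_\nu)\dot z_\nu$, with $\sup_t|DX_\nu(z_\nu)|\to0$. Since $\dot z_\nu$ has mean zero, Wirtinger's inequality gives $2\pi\|\dot z_\nu\|_{L^2}\le\|\ddot z_\nu\|_{L^2}$. Hence $\dot z_\nu=0$ for large $\nu$, a contradiction. ∎

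## 3. Periodic orbits through a prescribed ray

Let $p$ be a prime or $1$. Let $\Gamma$ be the group generated by $\zeta=e^{2\pi i/p}$. It acts freely on the unit sphere $W\subset\mathbb C^{pm}$. Write $\overline W=W/\Gamma$.

Call a smooth family $G_{w,t}:P\to\mathbb R$, for $(w,t)\in W\times S^1$, *admissible* if
$$G_{\zeta w,\,t+1/p}=G_{w,t}$$
and all the differentials $dG_{w,t}$ vanish outside one compact subset of $P$. Such a family is bounded.

**Proposition 2.** *Assume that $\alpha$ has no contractible closed Reeb orbit. Let $G$ be admissible, and let $c>\max_{W\times S^1\times\Sigma}G$. Suppose that every contractible 1-orbit of every $G_w$ has action either equal to $0$ or greater than $c$.*

*Then for every $x\in M$ there are $w\in W$ and a contractible 1-orbit $z$ of $G_w$, of action at most $c$, such that*
$$\pi(z(j/p))=x\qquad\text{for all }j\in\mathbb Z/p .$$

*Proof.*

**Step 1: the moduli space.** Let $c_0=\min G$. Choose $\delta>0$ so that $G<c$ on $\{|a|\le2\delta\}$. Let $U=L_0\chi(|a|/\delta-1)$, with $L_0>0$ so large that $U+c\ge G$ everywhere. The function $U$ vanishes on $\{|a|\le\delta\}$. By (H1), its contractible 1-orbits are constant, and so have nonnegative action.

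For $\ell\ge1$ and $\tau\in[0,1]$, define
$$\begin{aligned}
F^0_s&=(1-\chi(s))(U+c)+\chi(s)c_0,\\
F^1_{w,s,t}&=U+c+\chi(s+\ell+1)(G_{w,t}-U-c)+\chi(s-\ell)(c_0-G_{w,t}),\\
F^\tau&=(1-\tau)F^0+\tau F^1 .
\end{aligned}$$
Then $\partial_sF^\tau\le0$. Moreover $F^\tau=U+c$ for $s\le-\ell-1$, and $F^\tau=c_0$ for $s\ge\ell+1$. For $|s|\le\ell$ we have $F^1=G$.

Write $S^2=(\mathbb R\times S^1)\cup\{\pm\infty\}$. Let $\mathcal Z_\ell$ be the space of triples $(\tau,w,u)$ such that:

- $u:S^2\to P$ is smooth and null-homotopic;
- $u(-\infty)\in\Sigma$;
- $u$ solves (1) for $F^\tau_w$ on the cylinder.

Such a map $u$ is $J$-holomorphic near both poles. The group $\Gamma$ acts freely on $\mathcal Z_\ell$ by
$$\zeta\cdot(\tau,w,u)=\big(\tau,\ \zeta w,\ u(\cdot\,,\cdot-1/p)\big).$$
By (2), the action of $u(s,\cdot)$ is nonincreasing, with limits $c$ at $-\infty$ and $c_0$ at $+\infty$. So the energy is at most $E=c-c_0$.

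**Step 2: all solutions lie in one compact set, independent of $\ell$.** Choose $b>0$ so that $X_U$ and all $X_{G_{w,t}}$ vanish on $\{|a|\ge b\}$. On $\{|a\circ u|>b\}$ the map $u$ is $J$-holomorphic with area at most $E$, and $a\circ u$ is subharmonic. The maximum principle and the condition $u(-\infty)\in\Sigma$ give $a\circ u\le b$.

Suppose that $\min a\circ u_\nu\to-\infty$ for some sequence of solutions. Choose regular values $-b_\nu\in(-b-1,-b)$ of $a\circ u_\nu$, and put $Z_\nu=\{a\circ u_\nu\le-b_\nu\}$. Each component of $Z_\nu$ has genus zero and nonempty boundary, and $u_\nu$ is nonconstant on it. By Stokes' theorem,
$$\int_{Z_\nu}u_\nu^*d(\varphi\alpha)=\varphi(-b_\nu)\,e^{b_\nu}\int_{Z_\nu}u_\nu^*\omega\le e^{b+1}E .$$
By (C2), some closed Reeb orbit is a uniform limit of images under $\pi\circ u_\nu$ of loops in $S^2$. That orbit is contractible, a contradiction.

**Step 3: $\mathcal Z_\ell$ is compact in the $C^\infty$ topology.** Take a sequence $(\tau_\nu,w_\nu,u_\nu)$. By (C1), we may assume that the parameters converge and that $u_\nu\to u$ in $C^\infty_{\rm loc}(\mathbb R\times S^1)$. For $s\le-\ell-1$, identity (2) gives
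$$\int_{-\infty}^s\!\int_0^1|\partial_su_\nu|^2=-\mathcal A_U(u_\nu(s,\cdot)).\tag{3}$$
Hence $\mathcal A_U(u(s,\cdot))$ is nonpositive and monotone for these $s$. Its limit at $-\infty$ is the action of a contractible 1-orbit of $U$, which is nonnegative. So this limit is $0$. Using (3) at a fixed very negative $s$, we deduce:

$(*)$ For every sequence $s_\nu\to-\infty$, the energy of $u_\nu$ on $(-\infty,s_\nu]\times S^1$ tends to $0$.

Now let
$$s_\nu=\inf\{s:\max_t|a(u_\nu(s,t))|\ge\delta\}\in(-\infty,+\infty].$$
Suppose $s_\nu\to-\infty$ along a subsequence. By $(*)$ and (C1), a subsequence of $v_\nu=u_\nu(\cdot+s_\nu,\cdot)$ converges to an $s$-independent map $v$ with $\max_t|a(v(0,t))|=\delta$.

On the disc $\{s<0\}\cup\{-\infty\}$, however, the maps $v_\nu$ are $J$-holomorphic. Their areas tend to $0$ and their centres lie in $\Sigma$. So they subconverge there to a constant in $\Sigma$. Thus $v$ is this constant, a contradiction.

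Therefore the $s_\nu$ are bounded below, and the $u_\nu$ are $J$-holomorphic on fixed discs around both poles. By (C1), a subsequence converges smoothly on $S^2$.

**Step 4: a cobordism.** For $\tau=0$, identity (2) gives
$$\iint|\partial_su|^2=-\iint\chi'(s)\,U(u)\le0 .$$
So the solutions at $\tau=0$ are exactly the constant maps into $\Sigma$.

Let $\mathcal B$ be the Hilbert manifold of null-homotopic maps $u:S^2\to P$ of Sobolev class $H^3$ with $u(-\infty)\in\Sigma$. By elliptic regularity, $\mathcal Z_\ell/\Gamma$ is the zero set of the section
$$\mathcal S(\tau,w,u)=(du-X_{F^\tau_w}\otimes dt)^{0,1}$$
of the bundle with fibres $H^2(\Lambda^{0,1}\otimes u^*TP)$ over $[0,1]\times(W\times\mathcal B)/\Gamma$.

All maps close to a given $u\in\mathcal B$ send a fixed disc around $-\infty$ into $\{|a|<\delta\}$, where $X_U=0$. So $\mathcal S$ agrees locally with the section defined by a Hamiltonian term that vanishes near both poles. It is therefore smooth and Fredholm.

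At a zero, the linearisation in $u$ is a real Cauchy–Riemann operator on $S^2$, restricted to the cooriented hyperplane of sections tangent to $\Sigma$ at $-\infty$. It has index $(m+1)-1=m$. At $\tau=0$ the operator is the standard $\bar\partial$ on a trivial bundle. Its restriction is onto, with kernel the tangent space of $\Sigma$.

Determinant lines of real Cauchy–Riemann operators on $S^2$ are canonically oriented, by deformation to complex linear operators [MS, §3.1 and Appendix A]. These orientations, and that of $W$, are preserved by $\Gamma$. Hence the determinant line bundle of $\mathcal S$ is oriented over $\mathcal Z_\ell/\Gamma$.

By compactness, there are smooth sections $\mathcal S_1,\dots,\mathcal S_r$, vanishing at $\tau=0$, that span the cokernel of the linearisation in $u$ at every zero. Near $(\mathcal Z_\ell/\Gamma)\times\{0\}$, the equation
$$\mathcal S+\sum_i e_i\mathcal S_i=0,\qquad e\in\mathbb R^r,$$
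then defines an oriented finite-dimensional manifold with boundary. On this manifold the map $e$ has compact zero set $\mathcal Z_\ell/\Gamma$.

Choose a small regular value of $e$ and of its restriction to the boundary. Take its preimage in a compact neighbourhood of the zero set. We obtain a compact oriented manifold $\mathcal N$, as close to $\mathcal Z_\ell/\Gamma$ as we wish, with
$$\partial\mathcal N=\mathcal N_0\sqcup\mathcal N_1,\qquad \mathcal N_0=\overline W\times M .$$
Here $\mathcal N_i$ is the part over $\tau=i$.

**Step 5: some solution with $\tau=1$ satisfies $\pi(u(0,j/p))=x$ for all $j$.** We use coefficients in $\mathbb F_p$, or in $\mathbb F_2$ if $p=1$. Let $\Gamma$ permute the factors of $M^p$ cyclically, and put $\mathcal X=(W\times M^p)/\Gamma$. Define
$$\mathrm{ev}[\tau,w,u]=\big[w,\ (\pi u(0,j/p))_j\big]\in\mathcal X .$$
Let $\mathcal X_x=\overline W\times\{(x,\dots,x)\}$. A chart at $x$ identifies a neighbourhood of $\mathcal X_x$ with the vector bundle $\mathbb R^m\oplus V$ over $\overline W$. Here $\mathbb R^m$ is the diagonal, and
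$$V=W\times_\Gamma\Big\{(y_j)\in(\mathbb R^m)^p:\ \sum_j y_j=0\Big\}.$$

The Euler class $e(V)$ is nonzero:

- If $p=1$, it equals $1$.
- If $p=2$, it is the $m$-th power of the generator of $H^1(\mathbb{RP}^{4m-1})$.
- If $p$ is odd, $V$ is the sum of $m$ copies of each of the complex line bundles of weights $1,\dots,(p-1)/2$. So $e(V)$ is a nonzero multiple of $y^{m(p-1)/2}$, where $y$ generates $H^2(\overline W)$. In this lens space, $y^i\neq0$ for $i<pm$.

By Poincaré duality, choose $\beta\in H^*(\overline W)$ with $\langle\beta\cup e(V),[\overline W]\rangle\ne0$, and pull $\beta$ back to $\mathcal X$. Let $\Theta\in H^{pm}(\mathcal X)$ be the image of the Thom class of $\mathcal X_x$. It restricts to zero on $\mathcal X\setminus\mathcal X_x$.

On $\mathcal N_0$ the map $\mathrm{ev}$ is the diagonal inclusion. So $\mathrm{ev}^*\Theta=\pm e(V)\times o_M$ there, where $o_M\in H^m(M)$ is the orientation class. Hence
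$$\langle \mathrm{ev}^*(\beta\cup\Theta),[\mathcal N_0]\rangle\ne0 .$$
By cobordism, the same holds for $\mathcal N_1$. So $\mathrm{ev}(\mathcal N_1)$ meets $\mathcal X_x$. Since $\mathcal N$ can be taken arbitrarily close to the compact set $\mathcal Z_\ell/\Gamma$, the claim follows.

**Step 6: let $\ell\to\infty$.** By Step 2 and (C1), the solutions from Step 5 subconverge to a solution $v$ of (1) for some $G_w$. It has bounded image and finite energy, and $\pi(v(0,j/p))=x$ for all $j$. The loops $v(s,\cdot)$ are contractible and have action in $[c_0,c]$.

The limits of the action at $\pm\infty$ are therefore actions of contractible 1-orbits, and they are at most $c$. By hypothesis both are $0$. By (2), $\partial_sv=0$, so $z=v(0,\cdot)$ is the required orbit. ∎

## 4. Equivariant walls

Let $g$, $p$, $\phi^t$ and $\gamma$ be as in Theorem A.

**Lemma 3.** *Suppose that $\alpha$ has no closed Reeb orbit in the classes $\gamma^{\pm1}$. There is a compact set $C\subset P$ such that, for every $L>0$, there is a smooth family $K_w:P\to\mathbb R$, $w\in W$, with these properties:*

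1. *$K_{\zeta w}=K_w\circ g$.*
2. *$K_w\le1$ on $\Sigma$, and outside $C$ the function $K_w$ equals a constant that is at least $L$.*
3. *Every critical value of $K_w$ is $0$ or at least $L$.*
4. *$K_w$ has no nonconstant 1-orbit in the class $\gamma^{-1}$.*

*Proof.* Put $a_j=a\circ g^j$ and $\bar a=\frac1p\sum_ja_j$. By (H2), $\partial_aa_j=1$, and $|a_j-a|\le D$ for some constant $D$. Thus $|a_j-\bar a|\le2D$. The function $\bar a$ is $g$-invariant. The level sets of $a_j$ are the graphs of the constant multiples of $(g^j)^*\alpha$.

Cover $\overline W$ by evenly covered open sets $O_1,\dots,O_k$, and choose a subordinate partition of unity. Lift its $i$-th member to a single sheet over $O_i$, and extend by zero to a function $\theta_i$ on $W$. Then
$$\sum_{i=1}^k\ \sum_{j\in\mathbb Z/p}\theta_i(\zeta^{-j}w)=1 .$$
Moreover, *for each $i$ and $w$, at most one $j$ has $\theta_i(\zeta^{-j}w)\neq0$.*

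Set $b_i=i(2D+2)$, $b=b_k+2D+1$, and $C=\{|\bar a|\le b\}$. For $0<\varepsilon\le1$, define the smooth functions
$$B_w=\sum_{i,j}\theta_i(\zeta^{-j}w)\,\chi(|a_j|-b_i),\qquad K_w=LB_w+\varepsilon\,\chi(|\bar a|/b).$$

Shifting the index $j$ gives property 1. On $\Sigma$ we have $B_w=0$. On $\{|\bar a|\ge b\}$ we have $B_w=1$ and $K_w=L+\varepsilon$. This gives property 2.

A nonzero term of $\partial_aB_w$ has the sign of $a_j$ and occurs only where $|a_j|>2D$. It therefore has the sign of $\bar a$. For $0<|\bar a|<b$, the derivative $\partial_a\chi(|\bar a|/b)$ is nonzero and also has the sign of $\bar a$. So every critical point of $K_w$ lies in $\{\bar a=0\}$, where $K_w=0$, or in $\{|\bar a|\ge b\}$. This gives property 3.

For property 4, first consider $LB_w$. The terms with index $i$ are locally constant outside the shell
$$S_i=\{b_i-D\le|a|\le b_i+D+1\},$$
and these closed shells are pairwise disjoint. Near $S_i$ we therefore have, up to a locally constant function,
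$$B_w=\theta_i(\zeta^{-j}w)\,\chi(|a\circ g^j|-b_i)\qquad\text{for a single }j .$$
In particular, the Hessian of $B_w$ vanishes at every critical point.

A nonconstant 1-orbit $z$ of $LB_w$ lies in one shell, so $g^j\circ z$ is a nonconstant 1-orbit of a function of $a$. It is freely homotopic to $z$, because $g$ is isotopic to the identity. By (H1) and the hypothesis, $z$ is not in the class $\gamma^{-1}$.

Suppose now that property 4 fails for parameters $\varepsilon_\nu\to0$ and $w_\nu\to w$. The offending orbits lie in $C$. Lemma 1 then gives a nonconstant 1-orbit of $LB_w$ in the class $\gamma^{-1}$, which we have just excluded. So property 4 holds for all $w$ once $\varepsilon$ is small. ∎

## 5. Proof of Theorem A

Suppose that $\alpha$ has no closed Reeb orbit in the classes $1,\gamma,\gamma^{-1}$. Let $H_t$ be the Hamiltonian of the lifted isotopy $\phi^t$, as in (H2). The relation $\phi^{t+1/p}=\phi^t\circ g$ gives $H_{t+1/p}=H_t$.

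Take $C$ from Lemma 3. Choose a compactly supported smooth $\eta:P\to[0,1]$ equal to $1$ near $\bigcup_t\phi^t(C)$. Put
$$A=\max_{S^1\times P}|\eta H_t-\lambda(X_{\eta H_t})|,\qquad c=\max_{S^1\times\Sigma}|H_t|+2 .$$
These constants do not depend on $L$. Fix $L>A+c$, take $K_w$ from Lemma 3, and define
$$G_{w,t}=\eta H_t+K_w\circ(\phi^t)^{-1}.$$
Since $K_{\zeta w}\circ(\phi^{t+1/p})^{-1}=K_w\circ(\phi^t)^{-1}$, this family is admissible. Also $G<c$ on $\Sigma$.

Let $\psi^t$ and $\kappa^t$ be the flows of $\eta H_t$ and $K_w$. We have $\psi^t=\phi^t$ on $C$, and $K_w$ is constant outside $C$. So $K_w\circ(\phi^t)^{-1}=K_w\circ(\psi^t)^{-1}$. By (H3), the flow of $G_w$ is $\psi^t\circ\kappa^t$.

Let $z(t)=\psi^t(\kappa^t(y))$ be a contractible 1-orbit of $G_w$. We claim that $y$ is a critical point of $K_w$. This is clear if $y\notin C$. If $y\in C$, then $\kappa^t(y)$ stays in $C$, so
$$\kappa^t(y)=(\phi^t)^{-1}(z(t)).$$
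Since $\phi^1=\mathrm{id}$ and $z$ is contractible, this is a 1-orbit of $K_w$ in the class $\gamma^{-1}$. By Lemma 3(4), it is constant. This proves the claim.

Thus $z(t)=\psi^t(y)$, and
$$\mathcal A_{G_w}(z)=K_w(y)+\int_0^1\big(\eta H_t-\lambda(X_{\eta H_t})\big)(z(t))\,dt .$$
By Lemma 3(3), there are two cases.

- $K_w(y)\ge L$. Then the action is at least $L-A>c$.
- $K_w(y)=0$. Then $y\in C$ and $z(t)=\phi^t(y)$. By (H2), the action is $0$.

So Proposition 2 applies. For every $x\in M$ it gives an orbit of the second kind, $z(t)=\phi^t(y)$, with $\pi(z(0))=\pi(z(1/p))=x$. Since $\phi^{1/p}=g$, this says that $g(x)=x$. Hence $g=\mathrm{id}$, a contradiction. ∎

## 6. Proof of Theorem B and Corollary C

Let $\phi^t$ be the circle action. Assume that $\alpha$ has no contractible closed Reeb orbit.

### Proof of B(1)

Suppose $\gamma^d=1$ with $d\ge1$. The kernel of the action is finite, so $g=\phi^{d/p}\ne\mathrm{id}$ for a large prime $p$. Theorem A, applied to the loop $t\mapsto\phi^{dt}$, gives a contractible closed Reeb orbit. This is a contradiction.

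In particular, $Y$ has no zeros and all isotropy groups are finite.

### Proof of B(2)

Reversing the action exchanges the two assertions. So suppose that $\alpha(Y)<0$ at some $x\in M$, and that no closed Reeb orbit lies in the class $\gamma^{-1}$. We will contradict Proposition 2 with $p=1$.

Let $\mu=e^a\alpha(Y)$ be the momentum map on $P$. Choose $D$ with $|a\circ\phi^t-a|\le D$ for all $t$. Put
$$\bar a=\int_0^1a\circ\phi^t\,dt,\qquad \sigma=\bar a+\chi(-e^{-\bar a}\mu).$$
The functions $\mu,\bar a,\sigma$ are invariant under the action. They satisfy $\partial_a\bar a=\partial_a\sigma=1$ and $|\bar a-a|\le D$. We have $\sigma=\bar a$ where $\mu\ge0$, and $\bar a<\sigma\le\bar a+1$ where $\mu<0$.

**Step 1: cutting off $\mu$ at the negative end.** For $0<\delta<1/(D+2)$, let
$$\tilde\mu=\chi(\delta\sigma+2)\,\mu .$$
Then $\tilde\mu=\mu$ on $\{\bar a\ge-1/\delta\}$, and
$$\partial_a\tilde\mu=\big(\chi(\delta\sigma+2)+\delta\chi'(\delta\sigma+2)\big)\,\mu.\tag{4}$$
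At a critical point with $\sigma>-2/\delta$, equation (4) would give $\mu=0$, and then $d\mu=0$. This is impossible, since $Y$ has no zeros. So the critical set of $\tilde\mu$ is $\{\sigma\le-2/\delta\}$, where $\tilde\mu$ vanishes to infinite order.

*Claim. For small $\delta$, every contractible 1-orbit of $\tilde\mu$ is constant.*

The functions $\mu$ and $\sigma$ Poisson commute, so both are constant along trajectories of $\tilde\mu$. The vector field $\mu X_\sigma$ is translation invariant. It projects to a vector field $Z$ on $M$ that does not depend on $\delta$. A nonconstant 1-orbit of $\tilde\mu$ therefore projects to a nonconstant 1-orbit of $qY+\delta q'Z$, for constants $q\in[0,1]$ and $q'\in[0,\max\chi']$.

Suppose such contractible orbits exist for a sequence $\delta_\nu\to0$. Pass to a subsequence with $q_\nu\to q$. The field $qY$ either has no zeros or vanishes identically. So Lemma 1 gives a nonconstant contractible 1-orbit of $qY$.

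Then $q>0$, and $q$ is rational because the isotropy groups are finite. An iterate of this orbit thus represents a positive power of $\gamma$. This contradicts B(1) and proves the claim. Fix such a $\delta$.

**Step 2: the lower wall.** Let $b=2/\delta+D+2$. For $L,\varepsilon>0$, set
$$K^-=L\chi(-a-b)+\varepsilon\,\chi\Big(\frac{-\bar a-2/\delta}{2D+4}\Big),\qquad Q=\tilde\mu+K^- .$$
We find the critical points of $Q$ in three regions.

- On $\{\bar a\le-2/\delta-2D-4\}$ we have $Q=L+\varepsilon$.
- On $\{-2/\delta-2D-4<\bar a<-2/\delta\}$ we have $\partial_aK^-<0$. Also $\partial_a\tilde\mu\le0$ by (4), because $\sigma=\bar a<-2/\delta$ wherever $\mu\ge0$. So there are no critical points.
- On $\{\bar a\ge-2/\delta\}$ we have $K^-=0$ and $dK^-=0$. A critical point must then satisfy $\sigma\le-2/\delta$. Hence $\sigma=\bar a$ there, so $\mu\ge0$ and $Q=0$.

Thus:

$(**)$ At every critical point of $Q$, either $Q\ge L$, or $Q=0$ and $\mu\ge0$.

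*Claim. For fixed $L$ and small $\varepsilon$, every contractible 1-orbit of $Q$ is constant.*

On $\{\bar a\ge-1/\delta\}$ the flow is $\phi^t$, which preserves $\bar a$ and has noncontractible 1-orbits. So any nonconstant contractible 1-orbit lies in the compact set $\{-2/\delta-2D-4\le\bar a\le-1/\delta\}$.

For $\varepsilon=0$, the two summands $\tilde\mu$ and $L\chi(-a-b)$ have disjoint supports. Neither has a nonconstant contractible 1-orbit, by Step 1 and (H1). The Hessian of their sum vanishes at its critical points. The claim now follows from Lemma 1.

**Step 3: the upper wall.** Put
$$\eta=1-\chi(\bar a-2D-3),\qquad A=\max_P|\eta\mu-\lambda(X_{\eta\mu})|,\qquad c=\max_\Sigma|\mu|+1 .$$
The function defining $A$ has compact support, by (H2). Fix $L>A+c$, and then fix $\varepsilon$ as in Step 2. Define
$$K^+=L\chi(a-D-1),\qquad G_t=\eta Q+K^+\circ\phi^{-t}.$$
This is an admissible family for $p=1$, independent of $w$. On $\Sigma$ we have $G=\mu<c$.

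On $\{|\bar a|\le1\}$ we also have $G=\mu$, whose flow preserves $\bar a$. So each contractible 1-orbit $z$ of $G$ stays in $\{\bar a\le0\}$ or in $\{\bar a\ge0\}$.

In the first region, $G=Q$. By Step 2, $z$ is a critical point of $Q$, and its action is $Q(z)$.

In the second region, $G_t=\eta\mu+K^+\circ\psi^{-t}$, where $\psi^t$ is the flow of $\eta\mu$. Indeed, $\psi^t$ preserves $\bar a$ and equals $\phi^t$ on $\{\bar a\le2D+3\}$, while $K^+=L$ on $\{\bar a\ge2D+2\}$. By (H3), $z(t)=\psi^t(\kappa^t(y))$, where $\kappa^t$ is the flow of $K^+$.

If $K^+(y)<L$, then $\kappa^t(y)=\phi^{-t}(z(t))$ is a 1-orbit of $K^+$ in the class $\gamma^{-1}\ne1$. Since $K^+$ is a nondecreasing function of $a$, fact (H1) gives a closed Reeb orbit in the class $\gamma^{-1}$. We assumed that there is none. So $K^+(y)=L$, the point $y$ is critical for $K^+$, and $z(t)=\psi^t(y)$. The action of $z$ is then at least $L-A>c$.

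Together with $(**)$, this shows that every contractible 1-orbit of action at most $c$ is a constant of action $0$ at which $\mu\ge0$. Proposition 2 gives such an orbit on the ray $\pi^{-1}(x)$. But $\mu<0$ on that ray. This contradiction proves B(2).

### The strong Weinstein conjecture

A contractible closed orbit is null-homologous, so we may assume that there is none. If $\alpha(Y)$ takes both signs, B(2) gives two closed orbits whose homology classes sum to zero.

Otherwise, after reversing the action if necessary, $\alpha(Y)\ge0$. A zero of $\mu$ would then be a critical point of $\mu$, and would give a zero of $Y$. Hence $\alpha(Y)>0$, and $Y$ is the Reeb field of $\alpha'=\alpha/\alpha(Y)$.

Represent any class in $H^1(M;\mathbb R)$ by an invariant closed form $\beta$. Then $\beta(Y)$ is the constant $\langle[\beta],\gamma\rangle$. With $m=2n+1$, Stokes' theorem gives
$$\langle[\beta],\gamma\rangle\int_M\alpha'\wedge(d\alpha')^n=\int_M\beta\wedge(d\alpha')^n=0 .$$
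So $\gamma$ is torsion in $H_1(M;\mathbb Z)$. An iterate of the orbit given by B(2) is therefore null-homologous. This completes the proof of Theorem B. ∎

### Proof of Corollary C

(1) In each case some circle subgroup has an orbit class of finite order, so B(1) applies. If $\mathsf G$ is nonabelian, take a circle in its commutator subgroup, which has finite fundamental group.

(2) Suppose that $\alpha$ has no contractible closed orbit. By (1), $\mathsf G$ is a torus. Let $\Lambda=\mathrm{Hom}(S^1,\mathsf G)$. By B(1), the orbit class $v\mapsto\gamma_v$ is an injective homomorphism from $\Lambda$ to the centre of $\pi_1(M)$.

A nonzero contact vector field has a nonzero Hamiltonian. So for each $v\neq0$, B(2) gives a closed orbit in one of the classes $\gamma_v^{\pm1}$.

Suppose the orbits for $v$ and $v'$ cover the same simple orbit. Then $\gamma_v^{\,k}=\gamma_{v'}^{\,l}$ for some nonzero integers $k,l$, so $v$ and $v'$ are proportional. A lattice of rank at least two contains infinitely many pairwise nonproportional vectors, so there are infinitely many geometrically distinct closed orbits. ∎
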